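\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the number of Frobenius parabolic and seaweed subalgebras of
$\mathrm{sl}_n(\Bbbk)$ with a given number of parts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By viewing pairs of compositions as weights on a train track, we obtain an
asymptotic expansion for the number of Frobenius standard parabolic (resp.\ seaweed)
subalgebras with a fixed number of parts. The associated Dirichlet series extends
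meromorphically to a strip of width one beyond its abscissa of convergence. Its poles
there are real and simple, and their possible positions are given by the small
eigenvalues of a stratum of quadratic differentials. For smoothed sums, the exponent of
the remainder is optimal. The method applies to multicurves on any surface, and yields
an expansion with an explicit remainder for Mirzakhani's count of simple closed geodesics.
\end{abstract}

\section{Introduction}

The base field $\Bbbk$ is assumed to be algebraically closed, of characteristic zero.

For $n\geqslant1$, write $\mathcal C_n$ for the set of compositions of $n$. An element
$\mathbf a\in\mathcal C_n$ determines a parabolic subalgebra $\mathfrak p_{\mathbf a}$ of
block upper triangular matrices in $\mathrm{sl}_n(\Bbbk)$. A pair
$(\mathbf a^+,\mathbf a^-)\in\mathcal C_n\times\mathcal C_n$ determines the standard
seaweed subalgebra $\mathfrak p_{\mathbf a^+}\cap{}^t\mathfrak p_{\mathbf a^-}$ of Dergachev
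and Kirillov \cite{DK}. The choice $\mathbf a^-=(n)$ gives back the parabolic subalgebras.

The index of a Lie algebra is the least dimension of a stabilizer for the coadjoint
action, and a Lie algebra of index zero is called Frobenius. The index of a seaweed
subalgebra can be read off its meander graph. This graph has vertices $1,\dots,n$, with
nested arcs above the line reversing each block of $\mathbf a^+$, and nested arcs below
it reversing each block of $\mathbf a^-$. If it has $c$ cycles and $c'$ other components,
then the index is $2c+c'-1$ \cite{DK}.

Duflo and Yu \cite{DY} counted Frobenius subalgebras according to their number of parts.
They treated the case where this number stays within a fixed distance of its maximum, and
found that the count is eventually polynomial. We consider the opposite end of the range.
Fix $p^+,p^-\geqslant1$ and $m\geqslant0$, and set
$$
p=p^++p^-,\qquad d=p-1 .
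$$
We assume $p\geqslant3$. Let $F_n$ be the number of pairs
$(\mathbf a^+,\mathbf a^-)\in\mathcal C_n\times\mathcal C_n$, with $p^+$ and $p^-$ parts
respectively, whose seaweed subalgebra has index $m$. The Frobenius case is $m=0$.

In that case $F_n$ can be expressed through Euler's function when $p\leqslant4$. For
general $p$, Delecroix \cite{D} deduced from \cite{DGZZ} that
$\sum_{n\leqslant L}F_n\sim cL^d$, with an explicit constant $c>0$. He left the speed of
convergence open, and suggested that the remainder might be of order $L^{d-1}\log L$, as
it is for $p\leqslant 4$.

Our answer involves the following numbers. Let $\Q$ be a connected component of a stratum
of quadratic differentials. The group $\mathrm{SL}_2(\R)$ acts on the surfaces of area
one in $\Q$, and preserves the Masur--Veech measure. Its Casimir operator induces the
foliated hyperbolic Laplacian on rotation invariant functions. Avila and Gou\"ezel
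\cite[Main Theorem]{AG} proved that, for every $\eta>0$, the spectrum of this Laplacian
in $[0,\frac14-\eta]$ consists of finitely many eigenvalues. Let
$0=\lambda_0<\lambda_1<\cdots$ be the distinct eigenvalues smaller than $\frac14$. We call
$$
\eps_j=1-\sqrt{1-4\lambda_j}\in[0,1)
$$
the \emph{exponents} of $\Q$. Thus $\eps_0=0$, and only finitely many exponents lie below
any given $\alpha<1$. We shall prove the two theorems below.

\begin{theorem}\label{main}
Let $\eps_j$ be the exponents of the genus zero stratum $\Q(p-4,-1^p)$.
\begin{itemize}
\item[a)] The series $Z(s)=\sum_nF_nn^{-s}$ extends meromorphically to
$\operatorname{Re}s>d-1$. Its poles in this half-plane are simple, and are among the real
points $d-\eps_j$.
\end{itemize}
Let $r_j$ be the residue of $Z$ at $d-\eps_j$.
\begin{itemize}
\item[b)] Let $\phi$ be smooth with compact support in $(0,\infty)$, and set
$\widetilde\phi(s)=\int_0^\infty\phi(u)u^{s-1}du$. For every $\alpha<1$,
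$$
\sum_nF_n\,\phi(n/L)=\sum_{\eps_j<\alpha}r_j\,\widetilde\phi(d-\eps_j)\,L^{d-\eps_j}
+O(L^{d-\alpha}).
$$
\item[c)] For every $\beta<2/(d+5)$,
$$
\sum_{n\leqslant L}F_n=\sum_{\eps_j<\beta}\frac{r_j}{d-\eps_j}\,L^{d-\eps_j}+O(L^{d-\beta}).
$$
\end{itemize}
\end{theorem}

\begin{theorem}\label{geodesics}
Let $S$ be a closed hyperbolic surface of genus $g\geqslant2$, and $\gamma$ an integral
multicurve on $S$. Let $s(L)$ be the number of multicurves of length at most $L$ in the
mapping class group orbit of $\gamma$, and let $\eps_j$ be the exponents of the principal
stratum $\Q(1^{4g-4})$. For every $\beta<2/(6g-1)$, there are constants $c_j$ such that
$$
s(L)=\sum_{\eps_j<\beta}c_j\,L^{6g-6-\eps_j}+O(L^{6g-6-\beta}).
$$
\end{theorem}

Part b) of Theorem \ref{main} reaches, up to $L^{\eta}$ and for smoothed sums, the order
suggested by Delecroix, once finitely many real powers have been removed. One cannot in
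general replace its remainder by $o(L^{d-1})$, as we shall see in Section 5. We do not
decide which of the $r_j$ with $j\geqslant1$ vanish, and we do not reach the same order
for the sharp sum in part c).

Both theorems follow from a statement about arbitrary train tracks, Theorem
\ref{general}. The main ingredient in its proof is a way of passing from mixing to
counting with no loss in the exponent. We express the count as the value at one point of
a function $J_t$, where $t=\log L$. Averages of $J_t$ are matrix coefficients of
$\mathrm{SL}_2(\R)$, and derivatives of $J_t$ of every order are bounded independently of
$t$. Hence the averages determine the value at a point, up to an arbitrarily small loss.

The leading term in Theorem \ref{geodesics} is due to Mirzakhani \cite{M}. The closest
earlier result that we know is that of Eskin, Mirzakhani and Mohammadi \cite{EMM}, who
obtained a remainder $O(L^{6g-6-\kappa})$ with an unspecified $\kappa>0$. They count in
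train track charts by thickening pieces of stable and unstable leaves, and then apply
exponential mixing \cite{AGY,AR}. We use the same framework. Our Lemma \ref{transition}
is a variant of the non-expansion estimates of \cite{AGY}, and Lemma \ref{spectral} uses
the differential equation method of Ratner \cite{R} and Burger \cite{B}. Derivatives of
high order are also what allows \cite{AG} to reach the value $\frac14$. The form of the
expansions is modelled on lattice point counting in hyperbolic space \cite{LP}.

In Section 2 we attach a train track to pairs of compositions, state the general theorem
and introduce the charts that we call boxes. Section 3 compares two boxes along the
diagonal flow. The general theorem is proved in Section 4, and Theorems \ref{main} and
\ref{geodesics} are deduced in Section 5.

\section{Train tracks associated to pairs of compositions}

Let $S$ be a closed connected oriented surface. By a \emph{train track} we mean a
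connected trivalent graph $\tau\subset S$ whose three branches at each switch are
tangent, with two on one side and one on the other. We require every complementary region
to be an open disc with at least one cusp. We mark one point in each region, and denote
by $\Sigma$ the set of marked points. A \emph{side} of a region is the part of its
boundary between two consecutive cusps.

Let $\W$ be the cone of positive weights $x=(x_b)$ on the branches that satisfy the
switch conditions. An integral weight defines a multicurve in $S\setminus\Sigma$, with
$x_b$ parallel strands along the branch $b$.

\begin{definition}
A \emph{suspension} of $\tau$ consists of a height $h_b>0$ for each branch and a length
$\ell_c>0$ for each cusp, such that the heights along any side, from a cusp $c$ to a cusp
$c'$, add up to $\ell_c+\ell_{c'}$. We call $\tau$ \emph{admissible} if $\W\neq\emptyset$
and $\tau$ has a suspension.
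\end{definition}

Given a suspension and $x\in\W$, take a rectangle of width $x_b$ and height $h_b$ for
each branch. Glue the horizontal sides according to the switches. Then close up each
region by zipping its boundary into a star, with one \emph{leg} of length $\ell_c$ for
each cusp and with the marked point at the centre. The result is a flat surface, defined
by a quadratic differential. A region with $k$ cusps gives a cone point of angle $k\pi$.
These surfaces lie in a connected component $\Q$ of a stratum. We do not normalize the
area, and we allow regular marked points and squares of abelian differentials, as in
\cite{AG}.

Fix a set $\Gamma$ of isotopy classes of multicurves in $S\setminus\Sigma$. We assume
that it is invariant under the orientation preserving homeomorphisms of $(S,\Sigma)$, and
that its elements have a bounded number of components, parallel copies included. Let
$\W_\Gamma$ be the set of integral $x\in\W$ whose multicurve belongs to $\Gamma$.

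\begin{theorem}\label{general}
Let $\tau$ be admissible, let $V$ be the linear span of $\W$, and let $d=\dim V$. Let
$\eps_j$ be the exponents of $\Q$.
\begin{itemize}
\item[a)] If $f\in C_c^\infty(V)$ and $\alpha<1$, there are constants $c_j$ such that
$$
\sum_{x\in\W_\Gamma}f(x/L)=\sum_{\eps_j<\alpha}c_jL^{d-\eps_j}+O(L^{d-\alpha}).
$$
\item[b)] If $K\subset V$ is bounded and convex and $\beta<2/(d+5)$, there are constants
$c_j$ such that
$$
\sharp(\W_\Gamma\cap LK)=\sum_{\eps_j<\beta}c_jL^{d-\eps_j}+O(L^{d-\beta}).
$$
\end{itemize}
\end{theorem}

The track relevant to seaweed subalgebras lies on the sphere. Start with a vertical
branch, and let its upper end split into $p^+$ branches by means of $p^+-1$ switches. At
the end of each of these attach a \emph{loop}, that is, a branch whose two ends arrive on
the same side of a new switch. Do the same at the lower end, with $p^-$ in place of
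$p^+$. We denote this track by $\tau(p^+,p^-)$.

\begin{proposition}\label{seaweedtrack}
The track $\tau(p^+,p^-)$ is admissible, with $\Q=\Q(p-4,-1^p)$ and $\dim V=p-1$. Its
positive integral weights correspond bijectively to the pairs of compositions of a same
integer with $p^+$ and $p^-$ parts. The seaweed subalgebra has index $m$ if and only if
the multicurve has $m+1$ components.
\end{proposition}

\begin{proof}
Each of the $p$ loops bounds a region with one cusp. The remaining, outer, region has
$p-2$ cusps. Every outer side runs along at least one loop, and every loop occurs exactly
once in the outer boundary. Give length $1$ to the outer cusps, and a small height to the
branches that are not loops. The heights of the loops can then be chosen so that every
outer side has total height $2$. Give the cusp inside a loop half the height of that
loop. This is a suspension.

A weight is determined by its values $a_i^+$ and $a_i^-$ on the upper and lower loops,
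subject only to $\sum a_i^+=\sum a_i^-$. Let $n$ be this sum. The multicurve meets a
horizontal line in $2n$ points, and has a family of $a_i^\pm$ nested arcs for each part.
It is therefore the boundary of a regular neighbourhood of the meander graph. So it has
$2c+c'$ components, and the index formula of \cite{DK} finishes the proof.
\end{proof}

We return to a general admissible track. A \emph{prong} is a horizontal or vertical
direction issuing from a marked point. A surface in $\Q$ has $N$ prongs of each kind,
where $N$ is the number of cusps of $\tau$. Numbering the prongs of one kind defines a
finite cover of $\Q$. It is a manifold, because an automorphism fixing a prong is trivial.

We say that a flat surface has \emph{type $\Gamma$} if the vertical leaves through its
marked points cut it into cylinders of integral widths, and if the multicurve made of $w$
copies of the core of each cylinder of width $w$ is homeomorphic to an element of
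$\Gamma$. Homeomorphisms are understood to preserve the orientation and the set of marked
points. The gluing construction has the following properties.

\begin{itemize}
\item[{\bf (Ob1)}] The legs are the initial segments of lengths $\ell_c$ of the vertical
prongs. The switches are obtained by going horizontally from the free end of a leg, in
both directions, until a leg is met. So the rectangles can be recovered from the surface
once its vertical prongs are numbered by the cusps. They persist, with the same track and
the same $\ell_c$, under small deformations of the surface.
\item[{\bf (Ob2)}] Changing the widths does not change the horizontal measured foliation,
up to homeomorphism.
\item[{\bf (Ob3)}] The surface has type $\Gamma$ if and only if $x\in\W_\Gamma$. Indeed,
the vertical sides of the rectangles lie on leaves through marked points, so integral
cylinder widths force $x$ to be integral. Conversely, if $x$ is integral, the leaves at
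half-integral positions form the multicurve of $x$.
\item[{\bf (Ob4)}] Changing the $\ell_c$ slightly on a fixed surface moves the switches.
We may therefore assume that no marked point is a corner of a rectangle.
\end{itemize}

Next we recall period coordinates. A surface $X\in\Q$ has a double cover $\widehat X$,
possibly disconnected, on which the quadratic differential is the square of a $1$-form
$\omega$. The real and imaginary parts $(x,y)$ of the class of $\omega$ lie in the
anti-invariant part of $H^1(\widehat X,\widehat\Sigma;\R)$, and are local coordinates on
$\Q$. Changes of coordinates have the form $(x,y)\mapsto(Ax,Ay)$, where $A$ preserves the
integral lattice. This defines a Lebesgue measure on $\Q$. The group $\mathrm{SL}_2(\R)$
acts linearly on the pair $(x,y)$. In particular the diagonal flow is
$$
g_t(x,y)=(e^tx,e^{-t}y).
$$
A class $v$ can be evaluated, up to sign, on any path $\gamma$ in $X$ joining marked
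points. We write $v(\gamma)$ for the result.

For a branch $b$, let $e_b$ be a path which leaves a marked point along a leg, crosses
the rectangle of $b$ horizontally, and follows a leg to a marked point. These paths are
the edges of the triangulation dual to $\tau$. We write $v_b=v(e_b)$, with the sign for
which $x_b$ is the width of the rectangle.

\begin{lemma}\label{box}
The map $v\mapsto(v_b)$ identifies the space of anti-invariant classes with $V$. Given a
suspension, there are a ball $Y\subset V$ with centre $y_0$, and a bijection
$(x,y)\mapsto X(x,y)$ from $\W\times Y$ onto an open set $\B$ of surfaces with numbered
vertical prongs, with the following properties. The surface $X(x,y)$ has periods $(x,y)$.
It is glued from rectangles of widths $x_b$ and heights $h_b(y)$, with legs of lengths
$\ell_c$. The heights $h_b(y)$ lie between two positive constants, and $h_b(y_0)=h_b$.
\end{lemma}

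\begin{proof}
Fix one surface glued from the suspension. By (Ob1), all nearby surfaces decompose in the
same way. Their widths are the numbers $x(e_b)$. Their heights have the form
$\pm y(\gamma_b)\pm\ell_c\pm\ell_{c'}$, where $\gamma_b$ runs along two legs, the two
switches of $b$ and the rectangle of $b$. So the heights are affine functions of $y$.

The map $v\mapsto(v_b)$ is injective, since the $e_b$ are the edges of a triangulation.
Its image is $V$, since all nearby widths satisfying the switch conditions can be glued.
For $y$ in a small ball, we now keep the heights $h_b(y)$ and let the widths range over
all of $\W$. The real periods remain linear in the widths, and the imaginary periods do
not change. The resulting map is a local homeomorphism, and it is injective by (Ob1).
\end{proof}

We call $\B$ a \emph{box}. Exchanging the horizontal and vertical directions gives the
notion of a \emph{transposed box} $\B'$. Its elements have numbered horizontal prongs,
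and are written $X'(x',y')$. Here $y'$ ranges over the cone $\W'\subset V'$ of an
admissible track and gives the vertical sizes $y'_b$ of the rectangles, while $x'$ ranges
over a ball $Y'\subset V'$.

From now on we fix $\tau$, $\Gamma$, a suspension satisfying (Ob4), and a box $\B$. The
letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Properties of boxes relative to the diagonal flow}

Fix norms on $V$ and $V'$. If $\gamma$ is a path made of horizontal and vertical
segments, let $|\gamma|_h$ and $|\gamma|_v$ be the total lengths of its horizontal and of
its vertical segments.

\begin{lemma}\label{paths}
Let $\gamma$ be a path in $X(x,y)\in\B$ which joins marked points and consists of at most
three segments, each horizontal or vertical. Then, for all $v\in V$,
$$
|v(\gamma)|\leqslant C\,\|v\|\Bigl(1+|\gamma|_v+\frac{|\gamma|_h}{\min_bx_b}\Bigr).
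$$
\end{lemma}

\begin{proof}
A vertical segment crosses rectangles from bottom to top, and a horizontal segment
crosses them from side to side. Hence $\gamma$ is a concatenation of at most
$C(1+|\gamma|_v+|\gamma|_h/\min x_b)$ subpaths, each of which lies in one closed
rectangle and has its ends on the boundary of that rectangle.

A point on a leg can be joined to a marked point along the leg. A point on a switch can
be joined to a marked point along the switch and then along the leg of its cusp.
Inserting these connections turns each subpath into a path joining marked points. Since
rectangles are simply connected, these paths belong to a finite set of homotopy classes
which depends only on $\tau$. On each of them, $|v|$ is at most $C\|v\|$.
\end{proof}

Let $\B'$ be a transposed box. Suppose that $X(x,y)\in\B$, and that
$g_tX(x,y)=X'(x',y')\in\B'$ for some numbering of the horizontal prongs. Near such a
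point we have
\begin{equation}\label{A}
x'=e^tAx,\qquad y'=e^{-t}Ay ,
\end{equation}
for a constant lattice preserving isomorphism $A:V\to V'$.

\begin{lemma}\label{transition}
Suppose moreover that all the $x_b$ and all the $y'_b$ are at least $ce^{-t}$. Then, for
all $v\in V$, all $v'\in V'$ and all branches $b$ of the relevant track,
$$
\bigl|(e^{-t}Av)_b\bigr|\leqslant C\,\|v\|\,y'_b,\qquad
\bigl|(e^{-t}A^{-1}v')_b\bigr|\leqslant C\,\|v'\|\,x_b ,
$$
where $C$ depends only on $c$ and on the two boxes.
\end{lemma}

\begin{proof}
In $X'(x',y')$, the path $e'_b$ dual to $b$ has vertical length $y'_b$ and bounded
horizontal length. In $X(x,y)$, these lengths become $e^ty'_b$ and $O(e^{-t})$. Lemma
\ref{paths} gives
$$
e^{-t}|v(e'_b)|\leqslant C\|v\|\Bigl(e^{-t}+y'_b+\frac{e^{-2t}}{\min x_b}\Bigr)
\leqslant C\|v\|\,y'_b .
$$
This is the first inequality. The second follows by exchanging the two directions and
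the two boxes.
\end{proof}

The next lemma detects the condition $x\in\W_\Gamma$ with finitely many transposed boxes.

\begin{lemma}\label{slices}
There exist finitely many transposed boxes $\B'_i$, with centres $x'_i\in Y'_i$, and
constants $C_0,c_0>0$, such that the following statements hold.
\begin{itemize}
\item[a)] Every surface $X'_i(x'_i,y')$ has type $\Gamma$.
\item[b)] Let $x\in\W_\Gamma$ satisfy $\min x_b\geqslant C_0$, and let $t\in\R$. For each
of the $N!$ numberings of its horizontal prongs, the surface $g_tX(e^{-t}x,y_0)$ equals
$X'_i(x'_i,y')$ for exactly one pair $(i,y')$. Moreover $\min y'_b\geqslant c_0e^{-t}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose numbers $\ell'_1,\dots,\ell'_N$ which exceed the number of components of every
element of $\Gamma$, and such that $1,\ell'_1,\dots,\ell'_N$ are linearly independent
over $\mathbb Q$. Let $X\in\Q$ have type $\Gamma$ and numbered horizontal prongs. Draw
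the initial segment $s_k$ of length $\ell'_k$ of the $k$-th prong. Call $X$ \emph{good}
if these segments are disjoint apart from their origins and meet no further marked point.

Let $X$ be good. Every vertical cylinder is crossed completely by some $s_k$, because its
boundary contains a marked point and its width is less than $\ell'_k$. The free end of
$s_k$ lies inside a cylinder, at a distance congruent to $\pm\ell'_k$ modulo $1$ from its
boundary. So the closed vertical leaf through this free end contains no other free end,
and it meets some segment at an interior point.

From each free end, go vertically in both directions until a segment is met. The
complement of the $s_k$ is fibred by vertical intervals, and the new segments cut it into
rectangles. This presents $X$ as the surface glued, with the two directions exchanged,
from a train track and a suspension with legs $s_k$. The track has $N$ switches. The
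horizontal sizes of the rectangles are bounded, and have the form
$w\pm\ell'_k\pm\ell'_l$ with $w$ an integer. Hence, up to homeomorphism, only finitely
many pairs of a numbered track and a suspension occur.

Let $\B'_i$ be transposed boxes centred at these suspensions. Statement a) follows from
(Ob2). By (Ob1), a good numbered surface equals $X'_i(x'_i,y')$ for exactly one
$(i,y')$.

Now take $C_0>2\max\ell'_k$. Let $c_0$ be the least distance from a marked point on a
vertical side of a rectangle of $X(x,y_0)$ to the ends of that side. It does not depend
on $x$, and it is positive by (Ob4). Suppose $\min x_b\geqslant C_0$. Each $s_k$ then
lies in a single rectangle and covers less than half of its width. Each vertical side
carries at most one marked point. So the surface is good, and a vertical segment leaving
some $s_k$ from an interior point travels at least $c_0$ before it meets one of the
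segments again. Finally, $g_tX(e^{-t}x,y_0)$ is $X(x,y_0)$ with its vertical lengths
multiplied by $e^{-t}$. This proves b).
\end{proof}

\section{On the growth of $\W_\Gamma$}

Fix $\alpha\in(0,1)$ different from all the exponents, and let $\eps_0,\dots,\eps_q$ be
the exponents smaller than $\alpha$. For $r\in[1,2]$, define an operator on functions of
$t$ by
$$
D_r=\prod_{j=0}^{q}\bigl(\mathsf S_r-e^{-\eps_jr}\bigr),
\qquad\text{where }(\mathsf S_ru)(t)=u(t+r).
$$
It annihilates $e^{-\eps_jt}$ for $0\leqslant j\leqslant q$. All the estimates below are
uniform in $r$.

\begin{lemma}\label{recurrence}
Let $0<\beta\leqslant\alpha$, with $\beta$ different from all the exponents. Let $u$ be a
bounded function on $[0,\infty)$ such that $D_ru(t)=O(e^{-\beta t})$ for every
$r\in[1,2]$. Then there are constants $c_j$ such that
$u(t)=\sum_{\eps_j<\beta}c_je^{-\eps_jt}+O(e^{-\beta t})$.
\end{lemma}

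\begin{proof}
For fixed $r$, the hypothesis is a linear recurrence along each progression of step $r$.
Its characteristic roots $e^{-\eps_jr}$ are simple and different from $e^{-\beta r}$.
Solving it gives
$$
u(t)=\sum_{\eps_j<\beta}c_j^r(t)\,e^{-\eps_jt}+O(e^{-\beta t}),
$$
where the $c_j^r$ are bounded and $r$-periodic.

Suppose that for $i<j$ the functions $c_i^r$ are constants independent of $r$. Then
$c_j^1(t)-c_j^r(t)\to0$. So the $1$-periodic function $c_j^1(t+r)-c_j^1(t)$ tends to
zero, and hence vanishes. As $r\in[1,2]$ is arbitrary, $c_j^1$ is constant. The periodic
function $c_j^r$ tends to this constant, and therefore equals it. The lemma follows by
induction on $j$.
\end{proof}

Let $\pi$ be the unitary representation of $\mathrm{SL}_2(\R)$ on $L^2(\Q)$. It is a
multiple of the representation attached to the surfaces of area one. Let $H$, $U$ and
$U'$ be the operators by which the matrices
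$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ act. In period coordinates
they are, up to sign,
$$
x\cdot\partial_x-y\cdot\partial_y,\qquad y\cdot\partial_x,\qquad x\cdot\partial_y .
$$

\begin{lemma}\label{spectral}
There is $\alpha_1\in(\alpha,1)$ with the following property. Let $F,G\in C_c^\infty(\Q)$
and $t_0\in\R$, and set
$$
u(t)=\langle\pi(g_t)F,G\rangle,\qquad
M=\bigl(\|F\|+\|HF\|\bigr)\|G\|+e^{-2t_0}\|UF\|\,\|U'G\| .
$$
Then $|D_ru(t)|\leqslant CMe^{-\alpha_1(t-t_0)}$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Choose $\alpha<\alpha_1<\alpha_2<1$ such that $[\alpha,\alpha_2]$ contains no exponent.
The estimate is trivial for $t\leqslant t_0$, so we assume $\sigma=t-t_0\geqslant0$.

Decompose $\pi$ as a direct integral of irreducible representations. By the
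Cauchy--Schwarz inequality, it suffices to prove the estimate for smooth vectors $F$ and
$G$ in almost every component, with a uniform constant. The trivial representation gives
a constant $u$, which $D_r$ annihilates. On any other component, the Casimir operator
$-\frac14(H^2+2H+4U'U)$ acts by a real scalar $\lambda$. Since
$\pi(g_t)U'=e^{-2t}U'\pi(g_t)$, we get
$$
u''+2u'+4\lambda u=E,\qquad E(t)=4e^{-2t}\langle\pi(g_t)UF,U'G\rangle .
$$
Viewed as functions of $\sigma$, these satisfy $|u(0)|\leqslant M$,
$|u'(0)|\leqslant M$ and $|E|\leqslant4Me^{-2\sigma}$. Set $\nu^2=1-4\lambda$ and
$w=e^\sigma u$. Then $w''-\nu^2w=e^\sigma E$, so that
\begin{equation}\label{duhamel}
w(\sigma)=w(0)\cosh\nu\sigma+w'(0)\frac{\sinh\nu\sigma}{\nu}
+\int_0^\sigma\frac{\sinh\nu(\sigma-\xi)}{\nu}\,e^{\xi}E(\xi)\,d\xi .
\end{equation}
A component with $0<\lambda<\frac14$ belongs to the complementary series and has a
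rotation invariant vector. By the theorem of Avila and Gou\"ezel, almost every component
therefore falls under one of three cases.

\begin{itemize}
\item[i)] $\nu^2\leqslant(1-\alpha_2)^2$, where $\nu^2$ may be negative. Then
\eqref{duhamel} gives $|u|\leqslant CM(1+\sigma)e^{-\alpha_2\sigma}$.
\item[ii)] $\nu=1-\eps_j$ with $1\leqslant j\leqslant q$. Then \eqref{duhamel} gives
$w=ae^{\nu\sigma}+O(M)$ for some constant $a$. Thus
$u=ae^{-\eps_j\sigma}+O(Me^{-\sigma})$, and $D_r$ annihilates the first term.
\item[iii)] $\nu\geqslant1$. The function $z=u'+(1+\nu)u$ satisfies $z'-(\nu-1)z=E$. It
tends to zero, as do all matrix coefficients of a non-trivial irreducible unitary
representation \cite{HM}. Hence
$$
z(\sigma)=-\int_\sigma^\infty e^{(\nu-1)(\sigma-\xi)}E(\xi)\,d\xi=O(Me^{-2\sigma}).
$$
Integrating $u'+(1+\nu)u=z$ gives $|u|\leqslant CM(1+\sigma)e^{-2\sigma}$.
\end{itemize}
Only finitely many values of $\nu$ occur in case ii), so the constants are uniform.
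\end{proof}

For a bounded function $f$ on $V$ with bounded support, set
$$
\N_f(t)=e^{-dt}\sum_{x\in\W_\Gamma}f(e^{-t}x).
$$
This is bounded for $t\geqslant0$, because $\W_\Gamma$ lies in a lattice of $V$.

\begin{proposition}\label{key}
Let $T\geqslant1$. Let $f$ be a smooth function supported in a fixed ball of $V$, whose
derivatives of each order $k\geqslant0$ are bounded by $C_kT^k$. Then, for
$t\geqslant0$,
$$
|D_r\N_f(t)|\leqslant C\,T^{(d+3)/2}e^{-\alpha t},
$$
where $C$ depends on $f$ only through the ball and the $C_k$.
\end{proposition}

\begin{proof}
We may assume $T\leqslant e^t$, since otherwise the trivial bound suffices. Fix $t$. The
quantity $D_r\N_f(t)$ only involves values of $\N_f$ at times $t'\in[t,t+2q+2]$.

\paragraph{A decomposition of $f$.}
For $x\in\W$, set $\rho(x)=(\sum_b1/x_b)^{-1}$. This is comparable to $\min x_b$. Choose
a smooth function $\chi$ supported in $[\frac12,2]$ such that
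$\sum_\delta\chi(\rho/\delta)=1$ for $\rho>0$, where $\delta$ runs over the integral
powers of $2$. On $\W$, set
$$
f_\delta=f\cdot\chi(\rho/\delta).
$$
This function vanishes unless $\delta\leqslant C$. Its support is a compact subset of
$\W$, of volume $O(\delta)$, on which $\min x_b\geqslant\delta/2$.

Call a vector $u\in V$ \emph{small at $x$} if $|u_b|\leqslant x_b$ for all $b$. A
derivative of order $k$ of $1/\rho$ along vectors small at $x$ is at most $k!/\rho(x)$ in
absolute value. Consequently
\begin{equation}\label{small}
|\partial_{u_1}\cdots\partial_{u_k}f_\delta(x)|\leqslant C'_k\,T^k
\qquad\text{if $u_1,\dots,u_k$ are small at $x$},
\end{equation}
with constants independent of $\delta$.

The terms with $\delta<2C_0e^{-t}$ only see lattice points of norm $O(e^t)$ at which some
$x_b$ is bounded. There are $O(e^{(d-1)t})$ such points. So these terms contribute
$O(e^{-t})$ to $\N_f(t')$, and we discard them. For the remaining $\delta$, every lattice
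point in the support of $f_\delta(e^{-t'}\cdot)$ satisfies $\min x_b\geqslant C_0$.

\paragraph{A decomposition in the transposed boxes.}
Let $\B'=\B'_i$ be one of the boxes of Lemma \ref{slices}. The surfaces $X(x,y_0)$ with
$x$ in the support of $f$ have bounded area. So the points $y'$ given by part b) of that
lemma lie in a fixed bounded subset of $V'$. Choose $\psi\in C_c^\infty(V')$ equal to $1$
on this subset. Define $\rho'$ on $\W'$ in the same way as $\rho$, and set
$$
\psi_{\delta'}=\psi\cdot\chi(\rho'/\delta').
$$
It has the same properties as $f_\delta$, with $T=1$. By Lemma \ref{slices}, only the
values $ce^{-t}\leqslant\delta'\leqslant C$ matter. Altogether we retain $O((1+t)^2)$
triples $(i,\delta,\delta')$. We fix one of them.

\paragraph{The function $J_{t'}$.}
Let $\Z_{t'}$ be the set of pairs consisting of a surface $X(x,y)\in\B$ and a numbering
of its horizontal prongs for which $g_{t'}X(x,y)$ belongs to $\B'$. This is an open
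subset of a cover of $\B$ of degree $N!$, and it carries the four functions $x,y,x',y'$.
By \eqref{A}, the map $(y,x'):\Z_{t'}\to Y\times Y'$ is a local diffeomorphism with
Jacobian $e^{dt'}$.

Choose $\vartheta\in C_c^\infty(Y)$ and $\vartheta'\in C_c^\infty(Y')$ with
$\vartheta(y_0)=\vartheta'(x'_i)=1$. The function
$$
\Phi=f_\delta(x)\,\vartheta(y)\,\vartheta'(x')\,\psi_{\delta'}(y')
$$
is smooth and has compact support in $\Z_{t'}$. Define
$$
J_{t'}(y,x')=e^{-dt'}\sum\Phi(z),
$$
where the sum runs over the points $z\in\Z_{t'}$ lying above $(y,x')$. This is a smooth
function with compact support on $V\times V'$.

By Lemma \ref{slices} a) and (Ob3), a point above $(y_0,x'_i)$ satisfies
$e^{t'}x\in\W_\Gamma$. Conversely, by Lemma \ref{slices} b), each element of $\W_\Gamma$
that we have retained gives $N!$ such points in total. Therefore
\begin{equation}\label{count}
\N_f(t')=\frac1{N!}\sum_{i,\delta,\delta'}J_{t'}(y_0,x'_i)+O(e^{-t}).
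\end{equation}
We write $J$ for the result of applying $D_r$ to $t'\mapsto J_{t'}$ and evaluating at
$t$. It remains to bound $J(y_0,x'_i)$.

\paragraph{Derivatives of $J$.}
Use $(y,x')$ as local coordinates on $\Z_{t'}$. By \eqref{A}, moving $y$ by $v$ leaves
$x$ fixed and moves $y'$ by $e^{-t'}Av$. Moving $x'$ by $v'$ leaves $y'$ fixed and moves
$x$ by $e^{-t'}A^{-1}v'$.

Lemma \ref{transition} applies on the support of $\Phi$, because $\delta$ and $\delta'$
are at least $ce^{-t}$. For unit vectors $v$ and $v'$, it shows that these two
displacements are bounded multiples of vectors small at $y'$ and at $x$ respectively. By
\eqref{small}, a derivative of $\Phi$ of order $k$ in $y$ and of order $l$ in $x'$ is
thus $O_{k,l}(T^l)$.

The support of $\Phi$ has bounded volume, and the factor $e^{-dt'}$ cancels the Jacobian.
So the corresponding derivative of $J_{t'}$ has $L^1$ norm $O_{k,l}(T^l)$. Hence the
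Fourier transform of $J$ satisfies, for every $k$,
\begin{equation}\label{fourier}
|\widehat J(\xi,\xi')|\leqslant C''_k\bigl(1+\|\xi\|+\|\xi'\|/T\bigr)^{-k}.
\end{equation}

Identify $V$ and $V'$ with $\R^d$. Let $\Theta$ be a real Schwartz function whose Fourier
transform equals $1$ on the unit ball, and write $\Theta_R(v)=R^d\Theta(Rv)$. Take
$R=e^{\eta t}$, where $\eta=(\alpha_1-\alpha)/(2d+2)$. By \eqref{fourier} and Fourier
inversion,
\begin{equation}\label{average}
J(y_0,x'_i)=\iint J(y,x')\,\Theta_R(y_0-y)\,\Theta_{RT}(x'_i-x')\,dy\,dx'
+O_k(T^dR^{2d-k}).
\end{equation}
As $T\leqslant e^t$, the error is $O(e^{-t})$ once $k$ is chosen large enough.

\paragraph{Averages of $J$.}
Consider the functions
$$
f_\delta(x)\,\vartheta(y)\,\Theta_R(y_0-y)\ \text{ on }\B,\qquad
\psi_{\delta'}(y')\,\vartheta'(x')\,\Theta_{RT}(x'_i-x')\ \text{ on }\B' .
$$
Summing them over the numberings of the prongs gives functions $F,G\in C_c^\infty(\Q)$.
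With $J_{t'}$ in place of $J$, the integral in \eqref{average} is an integral over
$\Z_{t'}$. Up to a constant normalization of the measure on $\Q$, it equals
$$
\int_\Q F\cdot(G\circ g_{t'})=\langle\pi(g_{t'})F,G\rangle=u(t').
$$
So the integral in \eqref{average} is a constant multiple of $D_ru(t)$.

We now estimate the norms which appear in Lemma \ref{spectral}. The vector $x$ is small
at $x$. On the support of $f_\delta$, a bounded vector $y$ is $O(1/\delta)$ times a
vector small at $x$. The same holds for $x'$ on the support of $\psi_{\delta'}$, with
$\delta'$ in place of $\delta$. Since there are at most $N!$ numberings, \eqref{small}
gives
$$
\|F\|+\|HF\|\leqslant C\,TR\,\delta^{1/2}R^{d/2},\qquad
\|UF\|\leqslant C\,T\,\delta^{-1/2}R^{d/2},
$$
$$
\|G\|\leqslant C\,\delta'^{\,1/2}(RT)^{d/2},\qquad
\|U'G\|\leqslant C\,\delta'^{\,-1/2}(RT)^{d/2}.
$$
Define $t_0$ by $e^{2t_0}=T/(\delta\delta')$. Then
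$M\leqslant C(\delta\delta')^{1/2}R^{d+1}T^{d/2+1}$. Moreover
$e^{\alpha_1t_0}\leqslant Ce^{t_0}$, because $t_0$ is bounded below. The powers of
$\delta$ and $\delta'$ cancel, and Lemma \ref{spectral} yields
$$
|D_ru(t)|\leqslant C\,R^{d+1}\,T^{(d+3)/2}\,e^{-\alpha_1t}.
$$

\paragraph{End of the proof.}
By \eqref{average} and the choice of $R$,
$$
|J(y_0,x'_i)|\leqslant C\,T^{(d+3)/2}e^{-(\alpha+\alpha_1)t/2}.
$$
We apply $D_r$ to \eqref{count} and add up the $O((1+t)^2)$ terms. Since
$\alpha_1>\alpha$, this gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Increasing $\alpha$ or $\beta$ only strengthens the statements. So we may assume that
they are positive and are not exponents. Put $L=e^t$.

Part a) follows from Proposition \ref{key} with $T=1$, and Lemma \ref{recurrence}.

For part b), set $\alpha=(d+5)\beta/2<1$. We may assume that this is not an exponent
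either. Given $t\geqslant0$, let $T=e^{\beta t}$, and let $f$ be the convolution of the
indicator function $\mathbf 1_K$ with a smooth bump of mass one and radius $1/T$. It
satisfies the hypotheses of Proposition \ref{key}, with constants independent of $T$.

The functions $f$ and $\mathbf 1_K$ differ only within distance $1/T$ of the boundary of
$K$. Since $K$ is convex and $T\leqslant e^t$, we get
$\N_{\mathbf 1_K}(t')-\N_f(t')=O(1/T)$ for $t'\in[t,t+2q+2]$. Thus
$$
|D_r\N_{\mathbf 1_K}(t)|\leqslant C\bigl(T^{-1}+T^{(d+3)/2}e^{-\alpha t}\bigr)
=2Ce^{-\beta t},
$$
and Lemma \ref{recurrence} applies.
\end{proof}

\section{Frobenius subalgebras and simple closed geodesics}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\tau=\tau(p^+,p^-)$, and let $\Gamma$ be the set of multicurves with $m+1$
components. Let $n(x)$ be the sum of the weights of the upper loops. This linear form is
positive on $\overline\W\setminus\{0\}$. By Proposition \ref{seaweedtrack}, $F_n$ is the
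number of $x\in\W_\Gamma$ with $n(x)=n$.

On $\W$, the function $\phi(n(x))$ agrees with an element of $C_c^\infty(V)$. So Theorem
\ref{general} a) gives
$$
\sum_nF_n\,\phi(n/L)=\sum_{\eps_j<\alpha}c_j(\phi)L^{d-\eps_j}+O(L^{d-\alpha}).
$$
The left hand side vanishes for small $L$. For $\operatorname{Re}s>d$,
$$
\widetilde\phi(s)Z(s)=\int_0^\infty\Bigl(\sum_nF_n\,\phi(n/L)\Bigr)L^{-s-1}\,dL .
$$
It follows that $\widetilde\phi Z$ extends meromorphically to
$\operatorname{Re}s>d-\alpha$. Its only possible poles there are simple poles at the
points $d-\eps_j$, with residues $c_j(\phi)$. For any given $s$, we can choose $\phi$
with $\widetilde\phi(s)\neq0$. Letting $\alpha$ tend to $1$ proves a). We also get
$c_j(\phi)=r_j\widetilde\phi(d-\eps_j)$, which proves b).

For c), apply Theorem \ref{general} b) to $K=\{x\in\overline\W\,;\,n(x)\leqslant1\}$. The
coefficients are identified in the same way, from
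$Z(s)/s=\int_1^\infty(\sum_{n\leqslant L}F_n)L^{-s-1}dL$.
\end{proof}

In the notation of \cite{DY}, the number $F_{n,p}$ of Frobenius standard parabolic
subalgebras with $p\geqslant2$ parts corresponds to the pair $(p,1)$. Theorem \ref{main}
therefore applies to it, with $d=p$ and the stratum $\Q(p-3,-1^{p+1})$. The number
$\widetilde F_{n,p}$ of Frobenius standard seaweed subalgebras with $p\geqslant3$ parts
in total is a sum over the pairs with $p^++p^-=p$. All these pairs give the same stratum,
so the theorem applies to $\widetilde F_{n,p}$ as well, with $d=p-1$.

\begin{proof}[Proof of Theorem \ref{geodesics}]
We use the following standard facts; see \cite{PH}, and \cite{EMM} for their use in this
counting problem.
\begin{itemize}
\item[i)] There are finitely many trivalent birecurrent train tracks on $S$, all of whose
regions have three cusps, such that their closed cones of weights cover the space of
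measured laminations and their open cones are disjoint. Each cone has dimension $6g-6$
and embeds in that space. Its integral points correspond to the integral multicurves in
its image.
\item[ii)] Each of these tracks has a positive tangential measure. This means positive
heights $h_b$ for which the three sides of every region satisfy the weak triangle
inequalities.
\item[iii)] On each closed cone, the hyperbolic length is a continuous, homogeneous and
convex function, positive away from the origin. The convexity is due to Mirzakhani.
\end{itemize}

We first check that these tracks are admissible. Start from the heights in ii). At every
switch, add a small $\eta>0$ to the heights of the two branches forming the cusp, and
subtract $\eta$ from the height of the third. Every side gains $2\eta$, so the triangle
inequalities become strict. The equations $\ell_c+\ell_{c'}=$ (height of the side) then
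have a positive solution in each region. This is a suspension, and its stratum is
$\Q(1^{4g-4})$.

For each track, let $\Gamma$ be the set of multicurves in $S\setminus\Sigma$ whose
isotopy class in $S$ lies in the orbit of $\gamma$. Let $K$ be the set of weights of
length at most $1$, which is bounded and convex by iii). The boundaries of the cones
contain $O(L^{6g-7})$ multicurves of length at most $L$. The theorem follows by applying
Theorem \ref{general} b), with $d=6g-6$, to each track and adding the results.
\end{proof}

\begin{remark}
Theorem \ref{general} a) allows any smooth weight on the parts. So the expansion in
Theorem \ref{main} b) persists, with other coefficients and the same remainder, when each
subalgebra is counted with a weight that is a smooth function of
$(\mathbf a^+/n,\mathbf a^-/n)$ on the product of the two closed simplices.
\end{remark}

For small values of $p$, the series $Z$ can be computed. Let $m=0$ and $n\geqslant2$. We
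have $F_n=\varphi(n)$ for $(p^+,p^-)=(2,1)$, and $F_n=(n-2)\varphi(n)$ for
$(p^+,p^-)=(2,2)$; see \cite{D}. In these two cases,
$$
Z(s)=\frac{\zeta(s-1)}{\zeta(s)}-1
\qquad\text{and}\qquad
Z(s)=\frac{\zeta(s-2)}{\zeta(s-1)}-2\,\frac{\zeta(s-1)}{\zeta(s)}+1 .
$$
In the second case $d=3$, and $Z$ has a pole at $s=2=d-1$, with residue $-12/\pi^2$.
Hence the remainder in Theorem \ref{main} b) cannot in general be replaced by
$o(L^{d-1})$.

\end{document}
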